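\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{var}}

\title{Boundary Prediction and Polynomial-Time Learning\\ for DNF Formulas of Bounded Read}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning DNF formulas from uniformly distributed examples is one of the oldest problems in computational learning theory. We study it for read-$k$ formulas, in which each of the $n$ variables occurs in at most $k$ terms. Polynomial-time algorithms have long been known when $k=1$ and, for fixed $k$, when the formula is monotone. We show that for every fixed $k$, all read-$k$ formulas can be learned to error $\eps$ in time polynomial in $n/\eps$, without membership queries. For growing $k$ we obtain the running time $(n/\eps)^{O(\log k+\log\log(n/\eps))}$. At inverse polynomial error, this exponent is optimal for statistical query algorithms, up to a constant factor, once $k$ is at least a fixed positive power of $\log n$. Our algorithms first estimate the edge boundary of the set of negative examples and then use this estimate to locate the large Fourier coefficients of the formula.
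\end{abstract}

\section{Introduction}

A formula in disjunctive normal form (DNF) describes a Boolean function by a list of sufficient conditions. The question of whether such formulas can be learned efficiently goes back to \citet{val84}. In its most studied version, the target is
\begin{equation}\label{eq:dnf}
f=T_1\vee\dots\vee T_s:\{-1,1\}^n\to\{0,1\},
\end{equation}
where each term $T_j$ is a conjunction of literals. The learner observes independent pairs $(x,f(x))$ with $x$ uniform, and must output an efficiently evaluable hypothesis that differs from $f$ on at most a fraction $\eps$ of the cube.

The classical algorithm of \citet{ver90} takes time $n^{O(\log(s/\eps))}$. Polynomial time is possible if the learner may query $f$ at points of its choice \citep{jac97}, observes $f$ along a random walk \citep{bsh05}, or receives examples from a randomly perturbed product distribution \citep{kal09}. With uniform examples alone, the standard obstruction is a parity of $\log n$ unknown variables. It has a DNF of polynomial size, and statistical query algorithms need time $n^{\Omega(\log n)}$ to learn it \citep{blu94}.

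That DNF uses each relevant variable polynomially many times. It is therefore natural to ask what happens for \emph{read-$k$} formulas, in which each variable occurs in at most $k$ terms. From uniform examples, polynomial-time algorithms are known for read-once DNF \citep{kea87}, and, for fixed $k$, for monotone read-$k$ DNF \citep{han91} and read-$k$ decision trees \citep{han93}. Later work established strong Fourier concentration for general read-$k$ DNF \citep{kli10,lec21}, but the resulting learning algorithms need membership queries to find the large coefficients. To our knowledge, it has remained open whether general read-$k$ DNF formulas are learnable in polynomial time from uniform examples for every fixed $k$.

In this paper we answer this question affirmatively. For $2\le k\le n$ we give an algorithm with running time
\begin{equation}\label{eq:main}
(n/\eps)^{O(\min\{k,\ \log k+\log\log(n/\eps)\})}.
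\end{equation}
The widths, signs and overlaps of the terms are unrestricted. For polylogarithmic $k$ and inverse polynomial $\eps$, the bound is $n^{O(\log\log n)}$, compared with $n^{O(\log n)}$ for Verbeurgt's algorithm. Our algorithm uses only statistical queries. In that model it matches the parity lower bound $n^{\Omega(\log k)}$ for all $k\ge(\log n)^{\Omega(1)}$. For smaller $k$ we do not determine the best exponent.

Two difficulties arise once negations are allowed. Terms containing opposite literals can cancel each other's correlations with the label. In addition, a term can matter without ever being the only true term at a neighbor of a negative example. We deal with the two separately. We first learn which single flips turn a negative example into a positive one. We then show that this information suffices to recover the Fourier spectrum, even when it does not reveal the terms.

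\paragraph{Outline of the Paper.}
Section~\ref{sec:background} recalls the statistical query model and the reconstruction of a DNF from its large Fourier coefficients. Section~\ref{sec:boundary} introduces boundary predictors and reduces learning to the construction of such a predictor. Section~\ref{sec:estimation} gives two constructions, one for fixed $k$ and one for growing $k$. The main theorem and the lower bound are stated in Section~\ref{sec:theory}, and remaining questions are discussed in Section~\ref{sec:discussion}. All proofs are in Appendix~\ref{sec:proofs}.

\paragraph{Notation.}
The uniform measure on $\{-1,1\}^n$ is $\mu$, with expectation $\E$. The point $x^i$ is $x$ with coordinate $i$ flipped. For $I\subseteq[n]$, the \emph{$I$-cube} through $x$ consists of the points that agree with $x$ outside $I$. We write $\chi_S(x)=\prod_{i\in S}x_i$ and $\hat g(S)=\E[g\chi_S]$. Logarithms are to base $2$ unless another base is shown.

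A term is a conjunction of literals on distinct variables. We identify it with its indicator function and with the set on which it is true. Its set of variables is $\var(T)$, and its width is $|T|=|\var(T)|$. Throughout, \eqref{eq:dnf} is a fixed read-$k$ representation of the target with nonempty terms, and
\[
Z=f^{-1}(0)
\]
is the set of negative points. We assume $2\le k\le n$, so that $s\le n^2$. We also assume $\eps\le1/8$ and put $N=n/\eps$.

\section{Statistical Queries and Fourier Reconstruction}\label{sec:background}

\subsection{Statistical Queries}

A statistical query \citep{kea98} consists of a function $\psi:\{-1,1\}^n\times\{0,1\}\to[-1,1]$ and a tolerance $\tau$. The answer may be any number within $\tau$ of $\E[\psi(x,f(x))]$. We say that a randomized algorithm has \emph{cost} at most $C$ if it runs in time $C$, specifies its queries and its output by circuits, and uses tolerances of at least $1/C$.

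By Hoeffding's inequality, such an algorithm can be simulated from uniform examples in time polynomial in $C$. If labels are flipped independently with probability $\rho<1/2$, the simulation takes time polynomial in $C$ and $1/(1-2\rho)$ \citep{kea98}. A success probability of $2/3$ can be amplified by repetition and validation.

\subsection{Reconstruction from Large Coefficients}

Set
\begin{equation}\label{eq:dtheta}
d=\lceil\log(8n^2/\eps)\rceil,\qquad \theta=\frac{\eps}{40n^2}.
\end{equation}
The following result is due to \citet{kal09} and \citet{fel12}. We include its short proof in the form that we need.

\begin{lemma}[Reconstruction]\label{lem:reconstruct}
Suppose we are given a list $\mathcal S$ that contains every $S$ with $|S|\le d$ and $|\hat f(S)|\ge\theta$. Then an algorithm of cost polynomial in $N$ and $|\mathcal S|$ outputs, with probability at least $9/10$, a hypothesis with error at most $\eps$.
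\end{lemma}

The task is thus to find these sets without inspecting all $n^{\Theta(\log N)}$ candidates.

\section{Boundary Predictors for Read-$k$ Formulas}\label{sec:boundary}

\begin{definition}
A \emph{$\delta$-predictor} is a family of functions $b_1,\dots,b_n:\{-1,1\}^n\to\{0,1\}$ with
\[
\mu\{z\in Z:\ b_i(z)\ne f(z^i)\text{ for some } i\}\le\delta.
\]
\end{definition}

Even an exact predictor need not determine $f$. Consider the read-$3$ formula
\[
\bigvee_{j=1}^m\big[(x_j\wedge\bar y_j)\vee(\bar x_j\wedge y_j)\big]\ \vee\ (x_1\wedge\dots\wedge x_m).
\]
At a negative point, flipping any of the $2m$ variables gives a positive point, whether or not the last term is present. So a predictor lets us move within the connected component of a negative example, but says nothing about other components. We show that this is enough to search the spectrum.

For $z\in Z$, let $K_I(z)$ be the connected component of $z$, under single flips, in the intersection of $Z$ with the $I$-cube through $z$. Call $z$ \emph{$I$-enclosed} if for every $i\in I$ there is $v\in K_I(z)$ with $v^i\notin Z$. Put
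\[
q(I)=\mu\{z\in Z:\ z\text{ is $I$-enclosed}\}.
\]

\begin{lemma}[Enclosure]\label{lem:enclosed}
If $S\ne\varnothing$ and $I\subseteq S$, then $q(I)\ge|\hat f(S)|$.
\end{lemma}

This holds for every Boolean function. The read bound enters through the next lemma, which shows that few sets have large $q(I)$. Its proof counts families of terms that cover $I$, an approach used in the Fourier analysis of small-read formulas by \citet{lec21}.

\begin{lemma}[Counting]\label{lem:count}
Suppose $Z\neq\varnothing$ and $0<\tau\le1$. The number of sets $I$ with $|I|\le d$ and $q(I)\ge\tau$ is at most $(4k^3)^d\,\tau^{-2}\mu(Z)^{-2}$.
\end{lemma}

We can now grow candidate sets one variable at a time and discard those with small $q$. Searches of this form were used by \citet{bsh05} and \citet{awa13}, with statistics obtained from random walks and from local membership queries. Here the statistic is computed from a single labeled example and the predictor.

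\begin{theorem}[Reduction]\label{thm:reduction}
Let $\delta=\theta2^{-d}/4$. Given a $\delta$-predictor that can be evaluated in time $C$, an algorithm of cost $C^{O(1)}N^{O(\log k)}$ outputs, with probability at least $9/10$, a hypothesis with error at most $\eps$.
\end{theorem}

\section{Estimation of the Boundary}\label{sec:estimation}

Both of our estimators use summation by parts to move a difference operator from the unknown function $\1_Z$ onto a known weight. The weight is chosen to vanish on the part of the boundary whose contribution is unwanted. Weights that vanish on the boundary play a similar role in score matching on constrained domains \citep{hyv07,yu21}, where the domain is known.

\subsection{Estimation for Fixed $k$}\label{sec:fixed}

Let $x^{i\to\sigma}$ be $x$ with coordinate $i$ set to $\sigma$, and put $D_i(x)=\1_Z(x^{i\to1})-\1_Z(x^{i\to-1})$. For every weight $\omega$ that does not depend on $x_i$,
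\begin{equation}\label{eq:parts}
\E[D_i\,\omega]=2\,\E[x_i\1_Z(x)\,\omega(x)],
\end{equation}
and the right-hand side is available from one statistical query.

Let $\mathcal R_i$ be the set of terms of width at most $k$ that do not involve variable $i$, including the empty term. It has at most $M=(2n+1)^k$ elements. Put $\eta=\delta/(4nM^2)$. Using \eqref{eq:parts}, estimate $\E[D_iRR']$ to within $\eta$ for all $R,R'\in\mathcal R_i$. We \emph{accept} $R$ if its estimates have absolute value at most $\eta$ for every $R'$. Set $b_i(x)=0$ if some accepted $R\in\mathcal R_i$ is true at $x$, and $b_i(x)=1$ otherwise.

Width $k$ suffices because one literal is enough to falsify each term containing variable $i$. This is the familiar representation of a $k$-term DNF as a $k$-CNF \citep{pit88}. The second weight $R'$ prevents cancellation between the two signs of $D_i$.

\begin{theorem}[Fixed read]\label{thm:fixed}
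For every $\delta\in(0,1)$, this procedure outputs a $\delta$-predictor at cost $n^{O(k)}\delta^{-O(1)}$.
\end{theorem}

\subsection{Estimation for Growing $k$}\label{sec:growing}

A different idea reduces the exponent. Setting $r$ literals of a term to true multiplies its probability by $2^r$, while at most $kr$ terms are affected. For a term of nearly maximal weight, $r=O(\log k)$ literals should therefore overcome any cancellation. To exploit this, we remove the terms already found and treat separately the variables that those terms hold in place.

Let $\delta\le1/(16n)$ and set
\[
\alpha=\frac{\delta}{2n},\qquad w=\lceil\log(5k/\alpha)\rceil,\qquad r=\lceil\log_{6/5}(100k)\rceil,\qquad t=\lceil\log_{4/3}(2w)\rceil.
\]
The algorithm maintains a list $\mathcal H$ of terms of width at most $w$, initially empty. Let $H$ be the set of points at which no term of $\mathcal H$ is true, and for $x\in H$ let $L(x)=\{i:x^i\notin H\}$.

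For a term $A$ of width $r$, let $\pi_Ax$ be obtained from $x$ by setting the literals of $A$ to true. Define
\begin{equation}\label{eq:G}
G_A(x)=\1_H(x)\,\1_H(\pi_Ax)\,\big(\1_Z(x)-\1_Z(\pi_Ax)\big),\qquad e_A(P)=\E[G_AP],
\end{equation}
where $P$ is any conjunction of literals. With the known weight $\omega(x)=\1_H(x)\1_H(\pi_Ax)P(x)$,
\[
e_A(P)=\E\Big[\1_Z(x)\Big(\omega(x)-\sum_{y:\,\pi_Ay=x}\omega(y)\Big)\Big].
\]
After division by $2^r=k^{O(1)}$, this is a statistical query.

The algorithm runs for $n^2$ rounds, each consisting of the following steps.
\begin{enumerate}[label=(S\arabic*),leftmargin=35pt]
\item Repeat the following $10n\,2^{(w+1)t+1}$ times. Draw $t$ independent uniform points $x^{(1)},\dots,x^{(t)}$. If each lies in $H$ and has $|L(x^{(j)})|<w(w+2)$, propose every term of width at most $w$ that has fewer than $r$ variables outside $\bigcup_jL(x^{(j)})$.
\item For every term $A$ of width $r$ and every term $P$ of width at most $3r$, obtain estimates $\tilde e_A(P)$ and $\tilde e_A(P\wedge\ell)$, for all literals $\ell$, with error at most $\alpha/2$. Let
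\[
\Lambda=\big\{\ell:\ \tilde e_A(P\wedge\ell)\ge\tfrac23\tilde e_A(P)\big\}.
\]
If $|\Lambda|\le200w$, propose every term of width at most $w$ that is the conjunction of $A$ and a subset of $\Lambda$.
\item For each proposed term $R$, estimate $\mu(R\cap Z)$ with tolerance $\alpha/(2J)$. Add $R$ to $\mathcal H$ if the estimate is at most $\alpha/(2J)$.
\end{enumerate}
Here
\begin{equation}\label{eq:J}
J=n^2\Big[10n\,2^{(w+1)t+1}(2n+1)^r\big(2tw(w+2)+1\big)^w+(2n+1)^{4r}2^{200w}\Big]
\end{equation}
bounds the total number of proposals. After the last round, output $b_i(x)=1-\1_H(x^i)$.

The list may contain many terms that do not occur in \eqref{eq:dnf}, and the algorithm never needs to tell these apart from the terms of $f$. To measure progress, define for $V\subseteq[n]$
\begin{equation}\label{eq:EV}
E(V)=\{x\in H\setminus Z:\ \text{every term of $f$ that is true at $x$ has a variable in $V$}\}.
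\end{equation}
If $z\in Z$ and $z^i\in H\setminus Z$, then $z^i\in E(\{i\})$. So these sets account for all boundary edges that the current list misses.

\begin{lemma}[Progress]\label{lem:progress}
Suppose that at the start of a round $\mu(E(\{i\}))\ge\alpha$ for some $i$. Then, with probability at least $1-e^{-10n}$, the round proposes a term of $f$ that is not yet in $\mathcal H$.
\end{lemma}

The proof chooses $V$ to maximize $(4/5)^{|V|}\mu(E(V))$ and takes a term $T$ that covers a $1/(5k)$ fraction of $E(V)$. If most variables of $T$ are held in place by $H$, step (S1) finds $T$. Otherwise, flipping $r$ of them produces a set so large that, by maximality, most of it must lie in $Z$. In that case step (S2) finds $T$.

\begin{theorem}[Growing read]\label{thm:growing}
For $\delta\le1/(16n)$, this procedure outputs a $\delta$-predictor with probability at least $9/10$, at cost $n^{O(\log k)}\,\delta^{-O(\log\log(1/\delta))}$.
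\end{theorem}

\section{Theoretical Properties}\label{sec:theory}

Combining the reduction with the two estimators gives our main result.

\begin{theorem}[Learning read-$k$ DNF]\label{thm:main}
Let $2\le k\le n$ and $\eps\le1/8$. There is a statistical query algorithm that learns every read-$k$ DNF under the uniform distribution to error $\eps$, with probability at least $2/3$, at cost
\[
\min\Big\{n^{O(k)}\eps^{-O(\log k)},\ (n/\eps)^{O(\log k+\log\log(n/\eps))}\Big\}.
\]
The implied constants are absolute. In particular, for every fixed $k$, read-$k$ DNF formulas are learnable in polynomial time from uniform random examples, also under random classification noise of any fixed rate below $1/2$.
\end{theorem}

For comparison we record the bound that follows from the parity argument of \citet{kea98} and \citet{blu94}.

\begin{lemma}[Lower bound]\label{lem:lower}
Let $m=\lfloor\log k\rfloor+1$. If an algorithm learns read-$k$ DNF to error $1/4$ with probability $2/3$, using at most $Q$ statistical queries of tolerance at least $\tau$, then $Q/\tau^2+4\ge\frac23\binom nm$.
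\end{lemma}

Since $\binom nm\ge(n/m)^m=n^{\Omega(\log k)}$, the two bounds meet over a wide range of $k$.

\begin{corollary}\label{cor:tight}
Fix $c,c'>0$. For $(\log n)^c\le k\le n$ and $n^{-c'}\le\eps\le1/8$, the optimal cost of learning read-$k$ DNF with statistical queries under the uniform distribution is $n^{\Theta(\log k)}$.
\end{corollary}

Every function of $m$ variables is a read-$2^m$ DNF. An algorithm of any kind with running time $n^{o(\log k)}$ would therefore learn $m$-juntas in time $n^{o(m)}$, a well-known barrier; see \citet{mos04}.

\section{Discussion}\label{sec:discussion}

We have shown that bounded read suffices for polynomial-time learning of DNF formulas from uniform examples, with no monotonicity assumption and no membership queries. The argument has two independent parts: an estimate of the edge boundary of the negative set, and a Fourier search that explores connected components of that set. Theorem~\ref{thm:reduction} treats the predictor as a black box, so any better estimator can be used with it directly.

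Two questions remain. For $k=(\log n)^{o(1)}$ and inverse polynomial error, our bounds place the optimal statistical query exponent only between the orders $\log k$ and $\min\{k,\log\log n\}$. The factor $\log\log n$ comes from step (S1) alone, and it would be of interest to remove it. Also, our final hypothesis is a circuit, and we do not know whether a read-$k$ DNF hypothesis can be found in the same time.

\appendix
\section{Proofs}\label{sec:proofs}

We use three published results.
\begin{enumerate}[label=(F\arabic*),leftmargin=35pt]
\item \citep{gol89,kus93} Given the ability to evaluate $g:\{-1,1\}^n\to[-1,1]$, one can compute, with probability at least $1-\gamma$ and in time polynomial in $n$, $1/\theta$ and $\log(1/\gamma)$, a list containing every $S$ with $|\hat g(S)|\ge\theta$.
\item \citep{fin92} Let $F_1,\dots,F_s$ be nonnegative functions of independent variables, such that each variable is an argument of at most $k$ of them. Then $\E\prod_jF_j\le\prod_j(\E F_j^k)^{1/k}$.
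\item \citep{pat99} Let $H$ be the solution set of a CNF whose clauses have width at most $w$, and let $L(x)=\{i:x^i\notin H\}$. Then $\mu\{x\in H:|L(x)|\ge j\}\le2^{-j/w}$ for every $j\ge0$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:reconstruct}]
Let $g$ take values in $[0,1]$, and put $\Delta=\max_{|S|\le d}|\hat f(S)-\hat g(S)|$. Pointwise,
\[
|f-g|=2f(1-g)+(g-f),\qquad f(1-g)\le\sum_jT_j(1-g)=\sum_jT_j(f-g).
\]
The Fourier coefficients of a term are supported on subsets of its variables, and their absolute values sum to $1$. Hence $\E[T_j(f-g)]\le\Delta$ if $|T_j|\le d$. For wider terms, $\E[T_j(f-g)]\le\mu(T_j)\le2^{-d}$. It follows that
\begin{equation}\label{eq:l1}
\E|f-g|\le(2s+1)\Delta+2s2^{-d}.
\end{equation}

Start with $g=0$ and repeat the following step. Apply (F1) to $g$. For each $S$ in the resulting list or in $\mathcal S$, estimate $\E[(f-g)\chi_S]$ with tolerance $\theta$. If all estimates are smaller than $2\theta$ in absolute value, stop. Otherwise take an offending $S$, let $\sigma$ be the sign of its estimate, and replace $g$ by $g+\sigma\theta\chi_S$, truncated to $[0,1]$.

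At an update, $\sigma\E[(f-g)\chi_S]\ge\theta$. Since truncation cannot increase $|f-g|$, the quantity $\E(f-g)^2$ falls by at least $\theta^2$. There are thus at most $\theta^{-2}$ updates, and $g$ remains efficiently evaluable. Take $\gamma=\theta^2/20$, so that all calls to (F1) succeed with probability at least $9/10$.

At termination, $|\hat f(S)-\hat g(S)|$ is at most $3\theta$ for listed sets and at most $2\theta$ for unlisted sets of size at most $d$. By \eqref{eq:dtheta} and \eqref{eq:l1}, $\E|f-g|\le9n^2\theta+\eps/4\le\eps/2$. The indicator of $\{g\ge1/2\}$ therefore has error at most $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:enclosed}]
As $S\ne\varnothing$, we have $\hat f(S)=-\E[\1_Z\chi_S]$. The sets $K_I(z)$ partition $Z$, and either all or none of the points of such a component are $I$-enclosed. If a component $K$ is not enclosed, there is $i\in I$ with $v^i\in Z$ for all $v\in K$. Then flipping $i$ maps $K$ to itself and negates $\chi_S$, so $\E[\1_K\chi_S]=0$. The remaining components have total measure $q(I)$.
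\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
For $\mathcal F\subseteq[s]$ write $U(\mathcal F)=\bigcup_{j\in\mathcal F}\var(T_j)$, and put $p_j=2^{-|T_j|}$. By (F2),
\[
\mu(Z)=\E\prod_j(1-T_j)\le\prod_j(1-p_j)^{1/k}\le\exp\Big(-\frac1k\sum_jp_j\Big).
\]
This bound on $\sum_jp_j$ is known; compare \citet{kli10}. Let $T_j^+$ be the term on the same variables as $T_j$ with all literals positive. A second application of (F2) gives
\begin{equation}\label{eq:families}
\sum_{\mathcal F\subseteq[s]}k^{-|\mathcal F|}2^{-|U(\mathcal F)|}
=\E\prod_j\big(1+T_j^+/k\big)
\le\prod_j\big(1+(e-1)p_j\big)^{1/k}
\le\mu(Z)^{-2}.
\end{equation}

Now suppose $|I|\le d$ and $q(I)\ge\tau$. Let $z$ be $I$-enclosed. For each $i\in I$ there is $v\in Z$ in the $I$-cube through $z$ with $v^i\notin Z$. A term of $f$ that is true at $v^i$ contains variable $i$, and all its literals outside $I$ are true at $z$.

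There are at most $k^d$ ways to choose, for each $i\in I$, a term containing $i$. Hence there is a family $\mathcal F$ with $|\mathcal F|\le d$ and $I\subseteq U(\mathcal F)$ whose literals outside $I$ are all true with probability at least $\tau k^{-d}$. This probability is at most $2^{-|U(\mathcal F)\setminus I|}$, so
\[
2^{|U(\mathcal F)|}\le\beta:=(2k)^d/\tau.
\]
By \eqref{eq:families}, at most $k^d\beta\mu(Z)^{-2}$ families satisfy $|\mathcal F|\le d$ and $2^{|U(\mathcal F)|}\le\beta$. Each accounts for at most $\beta$ sets $I$. The total is at most $k^d\beta^2\mu(Z)^{-2}$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Estimate $\mu(Z)$ with tolerance $\eps/4$. If the estimate is at most $3\eps/4$, output the constant $1$. Otherwise $\mu(Z)\ge\eps/2$.

For $|I|\le d$ and a point $z$, run a graph search from $z$ that moves from $v$ to $v^i$ whenever $i\in I$ and $b_i(v)=0$. Declare $z$ enclosed if for each $i\in I$ some visited $v$ has $b_i(v)=1$. The search visits at most $2^d$ points. Let $\tilde q(I)$ be the measure of the points of $Z$ that are declared enclosed. It is the value of a statistical query.

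If $z\in Z$ and the predictor is correct at all points of $Z$ in the $I$-cube through $z$, the search visits exactly $K_I(z)$ and decides correctly. The $I$-cubes that contain a point of $Z$ where the predictor errs have total measure at most $2^d\delta$. Therefore $|\tilde q(I)-q(I)|\le\theta/4$.

Start with $\mathcal S=\{\varnothing\}$. For every $I\in\mathcal S$ with $|I|<d$ and every $i\notin I$, estimate $\tilde q(I\cup\{i\})$ with tolerance $\theta/8$. Add $I\cup\{i\}$ to $\mathcal S$ if the estimate is at least $\theta/2$. Every tested set with $q\ge\theta$ is added. By Lemma~\ref{lem:enclosed} and induction along a chain of subsets, $\mathcal S$ eventually contains every $S$ with $|S|\le d$ and $|\hat f(S)|\ge\theta$.

Conversely, every added set has $q\ge\theta/8$. Since $d=O(\log N)$, Lemma~\ref{lem:count} gives
\[
|\mathcal S|\le1+(4k^3)^d(8/\theta)^2(2/\eps)^2=N^{O(\log k)}.
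\]
The search makes at most $n|\mathcal S|$ queries, and Lemma~\ref{lem:reconstruct} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Fix $i$. Suppose first that $z$ and $z^i$ both lie in $Z$. Then each term of $f$ containing variable $i$ has a literal on another variable that is false at $z$. Choose one such literal per term. The conjunction of their negations is a term $R\in\mathcal R_i$ that is true at $z$. On $R$, all terms containing $i$ are false, so $D_iR=0$. Hence $R$ is accepted and $b_i(z)=0=f(z^i)$.

The predictor can thus err in direction $i$ only at points where $|D_i|=1$ and some accepted term is true. For $\sigma\in\{-1,1\}$, let $\mathcal R_i^\sigma$ consist of those $R'\in\mathcal R_i$ that contradict every term of $f$ containing the literal $x_i=\sigma$. On such an $R'$, changing $x_i$ from $-\sigma$ to $\sigma$ cannot make a term true, so $\sigma D_iR'\ge0$.

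If $\sigma D_i(x)=1$, then $x^{i\to\sigma}\in Z$. Choosing one false literal per term as above shows that some $R'\in\mathcal R_i^\sigma$ is true at $x$. Consequently
\[
|D_i|\le\sum_{\sigma=\pm1}\ \sum_{R'\in\mathcal R_i^\sigma}\sigma D_iR'
\]
pointwise. An accepted $R$ has $|\E[D_iRR']|\le2\eta$ for all $R'$, and so $\E[|D_i|R]\le4M\eta$. Summing over accepted $R$ and over $i$ bounds the error by $4nM^2\eta=\delta$. The procedure makes at most $nM^2$ queries of tolerance $\eta/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
We first select the term. Put $\lambda=5/4$, choose $V\subseteq[n]$ to maximize $\lambda^{-|V|}\mu(E(V))$, and let $a=\mu(E(V))$. Since $E(\varnothing)=\varnothing$, the hypothesis gives $V\ne\varnothing$ and $a\ge\lambda^{|V|-1}\alpha\ge\alpha$. By maximality,
\begin{equation}\label{eq:max}
\mu(E(V'))\le\lambda^{|V'|-|V|}a\qquad\text{for all }V'\subseteq[n].
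\end{equation}
Fix $v\in V$. By \eqref{eq:max}, the set $E(V)\setminus E(V\setminus\{v\})$ has measure at least $a/5$. At each of its points, one of the at most $k$ terms of $f$ containing $v$ is true. Hence there is a term $T$ of $f$ such that
\[
F_0=T\cap E(V)\quad\text{satisfies}\quad\mu(F_0)\ge\frac a{5k}\ge2^{-w}.
\]
In particular $|T|\le w$. Moreover $T\notin\mathcal H$, because $T$ meets $H$.

Next we enlarge $F_0$ inside $H$. Put $S_0=\varnothing$. Given $F_j$ and $S_j$ with $j<r$, look for $i\in\var(T)\setminus S_j$ such that $x^i\in H$ for at least half of the points $x\in F_j$. If there is none, stop. Otherwise set
\[
S_{j+1}=S_j\cup\{i\},\qquad F_{j+1}=F_j\cup\{x^i:\ x\in F_j,\ x^i\in H\}.
\]
By induction, $F_j\subseteq H$, and each point of $F_j$ agrees with some point of $F_0$ outside $S_j$. So coordinate $i$ is constant on $F_j$, the union above is disjoint, and $\mu(F_{j+1})\ge\frac32\mu(F_j)$.

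\medskip
(I) \emph{The construction stops at some $j<r$.} Then each $i\in\var(T)\setminus S_j$ belongs to $L(x)$ for more than half of the points $x\in F_j$. Let $F^*$ consist of the points of $F_j$ with $|L(x)|<w(w+2)$. By (F3),
\[
\mu(F_j\setminus F^*)\le2^{-w-2}\le\mu(F_j)/4.
\]
Hence $\mu(F^*)\ge2^{-w-1}$, and each $i\in\var(T)\setminus S_j$ belongs to $L(x)$ for at least a quarter of the points $x\in F^*$.

In one repetition of (S1), all $t$ points lie in $F^*$ with probability at least $2^{-(w+1)t}$. Conditionally on this event, the union of their sets $L$ fails to contain $\var(T)\setminus S_j$ with probability at most $w(3/4)^t\le1/2$. Since $|S_j|<r$, each repetition proposes $T$ with probability at least $2^{-(w+1)t-1}$. All repetitions fail with probability at most $e^{-10n}$.

\medskip
(II) \emph{The construction reaches $j=r$.} Write $S=S_r$ and $B=\lambda^ra\ge\alpha$. By the choice of $r$,
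\[
\mu(F_r)\ge(3/2)^r\frac a{5k}=\frac{(6/5)^r}{5k}\,B\ge20B.
\]
Let $A$ be the conjunction of the literals of $T$ on $S$. Then $\pi_A(F_r)\subseteq F_0\subseteq E(V)$. If a term of $f$ is true at $x\in F_r$ and has no variable in $S$, it is also true at $\pi_Ax$, and so it has a variable in $V$. Thus $F_r\setminus Z\subseteq E(V\cup S)$, and \eqref{eq:max} yields
\begin{equation}\label{eq:signal}
\mu(F_r\cap Z)\ge19B.
\end{equation}
On $F_r\cap Z$ we have $G_A=1$, and all literals of $T$ outside $S$ are true.

If $G_A(x)=-1$, then $x\in H\setminus Z$ and $\pi_Ax\in Z$, so $x\in E(S)$. In the same way, $G_A(x)=1$ implies $\pi_Ax\in E(S)$. Each point has at most $2^r$ preimages under $\pi_A$, and $\mu(E(S))\le B$ by \eqref{eq:max}. Hence
\begin{equation}\label{eq:noise}
\mu\{G_A=-1\}\le B,\qquad\mu\{G_A=1\}\le2^rB.
\end{equation}
By \eqref{eq:signal} and \eqref{eq:noise}, every conjunction $P$ of literals of $T$ outside $S$ satisfies
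\[
18B\le e_A(P)\le2^rB.
\]

Start with the empty conjunction $P$. As long as some literal $\ell$ of $T$ outside $S$ has $e_A(P\wedge\ell)<\frac34e_A(P)$, add it to $P$. Since $(4/3)^3>2$, this ends after at most $3r$ steps. Step (S2) therefore considers the resulting pair $(A,P)$. Put $\beta=e_A(P)\ge18B$. The estimates in (S2) have error at most $\alpha/2\le\beta/36$.

Every literal $\ell$ of $T$ outside $S$ satisfies
\[
\tilde e_A(P\wedge\ell)\ge\big(\tfrac34-\tfrac1{36}\big)\beta\ge\tfrac23\cdot\tfrac{37}{36}\,\beta\ge\tfrac23\,\tilde e_A(P),
\]
and so belongs to $\Lambda$. It remains to bound $|\Lambda|$. Let $Y=P\cap\{G_A=1\}$. By \eqref{eq:noise}, $\beta\le\mu(Y)\le\beta+B\le\frac{19}{18}\beta$. For every $\ell\in\Lambda$,
\[
\mu(Y\cap\ell)\ge e_A(P\wedge\ell)\ge\big(\tfrac23\cdot\tfrac{35}{36}-\tfrac1{36}\big)\beta\ge0.6\,\beta\ge0.55\,\mu(Y).
\]
Thus the literals in $\Lambda$ involve distinct variables. Under the uniform distribution on $Y$, each of these variables has entropy at most $1-1/200$ bits. Subadditivity of entropy gives $n+\log\mu(Y)\le n-|\Lambda|/200$. As $\mu(Y)\ge\alpha\ge2^{-w}$, we obtain $|\Lambda|\le200w$. Hence (S2) proposes $T$, whatever valid answers the queries receive.
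\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
A term of $f$ is disjoint from $Z$, so it passes (S3) whenever it is proposed. Every term that passes has $\mu(R\cap Z)\le\alpha/J$. Therefore $\mu(Z\setminus H)\le\alpha$ at all times.

With probability at least $1-n^2e^{-10n}\ge9/10$, the conclusion of Lemma~\ref{lem:progress} holds in every round in which its hypothesis holds. On this event, $\mu(E(\{i\}))<\alpha$ for all $i$ at the end. Indeed, the sets $E(\{i\})$ only shrink over time. If one of them had measure at least $\alpha$ at the end, each of the $n^2\ge s$ rounds would have added a new term of $f$. Then $H\subseteq Z$ and $E(\{i\})=\varnothing$, a contradiction.

If $z\in Z$ and $b_i(z)\ne f(z^i)$, then $z^i$ lies in $Z\setminus H$ or in $E(\{i\})$. Summing over $i$ bounds the error by $2n\alpha=\delta$.

Finally, $k\le n\le1/\delta$ gives $w=O(\log(1/\delta))$, while $r=O(\log k)$ and $t=O(\log w)$. By \eqref{eq:J}, $J=n^{O(\log k)}2^{O(w\log w)}$. The list has at most $J$ terms, so the cost is polynomial in $J$.
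\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The value $\delta=\theta2^{-d}/4$ satisfies $N^{-O(1)}\le\delta\le1/(16n)$. Construct a $\delta$-predictor by Theorem~\ref{thm:fixed} or Theorem~\ref{thm:growing}, whichever has the smaller cost, and apply Theorem~\ref{thm:reduction}. The success probability is at least $4/5$. The cost is $n^{O(k)}N^{O(\log k)}$ in the first case and $N^{O(\log k+\log\log N)}$ in the second. The statements about random examples follow from the simulations recalled in Section~\ref{sec:background}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
For $|S|=m$, the function $f_S=(1-\chi_S)/2$ has a DNF with $2^{m-1}\le k$ terms. Any query can be written as $\psi(x,f_S(x))=\psi_0(x)+\psi_1(x)\chi_S(x)$, where $\psi_0,\psi_1$ do not depend on $S$ and $|\psi_1|\le1$. By Parseval's identity, $\E\psi_0$ is a valid answer for all but at most $\tau^{-2}$ sets $S$. Let the oracle give this answer whenever it is valid.

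Fix the random choices of the algorithm. It then sees the same answers, and outputs the same hypothesis $h$, for all but at most $Q/\tau^2$ targets. Error at most $1/4$ on $f_S$ requires $\E[(1-2h)\chi_S]\ge1/2$, which holds for at most four sets $S$. Averaging over $S$ and over the random choices gives the claim.
\end{proof}

\end{document}
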